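\documentclass[11pt]{amsart}
\usepackage[text={6.3in,9in},centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The Chalker--Coddington model on hyperbolic lattices]
{Absolutely continuous spectrum of the Chalker--Coddington model on hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

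\begin{abstract}
We study the Chalker--Coddington model of the quantum Hall transition, with independent uniform phases, on periodic four-valent tessellations of the hyperbolic plane. We introduce a winding number which is defined at finite spectral resolution and needs no spectral gap. We show that it is almost deterministic whenever the local density of states is small in probability. As an application, on every such tessellation there is a value of the tunnelling parameter at which the spectrum is almost surely purely absolutely continuous. On self-dual tessellations, which include all regular tilings by right-angled polygons, the symmetric point is such a value, and the transport there is ballistic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is delocalization in the network model of Chalker and Coddington \cite{CC} for the integer quantum Hall transition. A particle moves along the directed edges of a four-valent planar graph. At each vertex it turns left with amplitude $\cos\theta$ or right with amplitude $i\sin\theta$, and on each edge it acquires an independent, uniformly distributed phase. One step of the evolution is a random unitary operator $U$. For $\theta=0$ and $\theta=\pi/2$ the particle circles a single face, in opposite senses, and localization is expected to fail somewhere in between.

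For the square lattice, Asch, Bourget and Joye proved localization on cylinders \cite{ABJ1} and, in the plane, for $\theta$ near the two ends \cite{ABJ2}. They obtained absolutely continuous spectrum along an imposed interface between the two chiralities \cite{ABJ3}. For random Landau Hamiltonians, Germinet, Klein and Schenker \cite{GKS} deduced dynamical delocalization from the jump of the Hall conductance, by an argument which does not determine the spectral type. The classical results on absolutely continuous spectrum with homogeneous independent disorder concern trees: see Klein \cite{Kl} and Aizenman--Warzel \cite{AW} for the Anderson model, and Hamza--Joye \cite{HJ} for unitary models. Their proofs exploit the absence of cycles. On tessellations of the hyperbolic plane, which have cycles at all scales, extended states have been seen numerically \cite{CMB}. The classical counterpart is a theorem of Benjamini and Schramm \cite{BS}, which yields infinite interfaces for percolation at the self-dual point.

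We solve the delocalization problem for the Chalker--Coddington model on hyperbolic lattices in the following form.
\begin{itemize}
\item On every periodic four-valent tessellation there is an angle $\theta_c\in(0,\pi/2)$ at which $U$ has, almost surely, \emph{purely} absolutely continuous spectrum, covering the unit circle (Theorem \ref{thm:general}).
\item On a self-dual tessellation\footnote{For example, the tiling by regular right-angled $p$-gons, for any $p\ge5$.} one can take $\theta_c=\pi/4$. The mean displacement $\mathsf D(n)$ after $n$ steps then satisfies (Theorem \ref{thm:selfdual})
\begin{align}\label{eq:ballistic}
\liminf_{N\to\infty}\frac1{N^2}\sum_{n=1}^N\mathsf D(n)>0 .
\end{align}
\end{itemize}
There is no small parameter in these statements. We know of no earlier proof of absolutely continuous spectrum for the homogeneous model on a tessellation of a plane. We do not prove that such angles fill an interval, and the method does not apply to the square lattice.

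The first ingredient (\S\ref{sec:comm}) is an estimate for commutators $[F,u]$. Here $F$ is a function which extends continuously to the circle at infinity, and $u$ is a M\"obius transform of $U$ which magnifies a short arc of the spectrum. The main observation, Proposition \ref{prop:comm}, is that $[F,u]$ is small as soon as the local density of states is small in probability, however short the arc.

The second ingredient (\S\ref{sec:index}) is an integer which is defined when $\norm{[F,u]}<2$. It combines Laughlin's flux insertion \cite{La}, cf.\ \cite{ASS,BES}, with the winding number of almost commuting unitaries of Exel and Loring \cite{EL}. This integer is nearly invariant under translations of the disorder. Bernoulli shifts of non-amenable groups have a spectral gap,\footnote{See Lyons--Nazarov \cite{LN} for a use of this fact in the theory of factors of independent variables.} so it is nearly deterministic. At the self-dual point, however, its distribution is nearly symmetric about $-1/2$. Hence the local density of states cannot be small there.

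Finally, in \S\ref{sec:spectrum} we exclude singular spectrum by a zero-one law, which adapts to unitary operators an argument of Jak\v si\'c and Last \cite{JL}.

\section{Commutators with Boundary Functions}\label{sec:comm}

\subsection{Notations for the network}

Let $\HH$ be the oriented hyperbolic plane, with distance $d$. A \emph{network} is a locally finite tessellation of $\HH$ by compact polygons, with four edges at each vertex, which is invariant under a cocompact Fuchsian group $\Gamma$. Let $V$ and $E$ be its sets of vertices and edges. Colour the faces black and white as on a chessboard. Passing to a subgroup of finite index, we assume that $\Gamma$ is torsion-free and preserves the colours.

We direct each edge so that its black face lies on its left. Then $\Gamma$ acts freely on $E$, and we fix a finite set $E_0$ of orbit representatives. An edge $e$ runs from $e^-$ to $e^+$. In distances and angles, $e$ always stands for the point $e^+$. The successors of $e$ along its black and its white face are denoted by $e_L$ and $e_R$.

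For $\theta\in[0,\pi/2]$, define operators on $\ell^2(E)$ by
\begin{align*}
S_\theta\delta_e=\cos\theta\,\delta_{e_L}+i\sin\theta\,\delta_{e_R},\qquad U=U_\omega=DS_\theta D' .
\end{align*}
The operator $S_\theta$ consists of one unitary $2\times2$ block for each vertex, which maps the incoming edges to the outgoing ones. The operators $D,D'$ are diagonal. Their entries form a point $\omega\in\Omega=(\T^2)^E$, and $\Omega$ carries the Haar measure $\PP$.\footnote{Conjugation by $D'$ gives the customary form $(D'D)S_\theta$, with one uniform phase per edge.} Symmetries of the network act on $\ell^2(E)$ by permutations, and $\Gamma$ acts on $\Omega$ by shifts. We have
\begin{align}\label{eq:invariance}
U_{\gamma\omega}=\gamma U_\omega\gamma^{-1}\quad(\gamma\in\Gamma),\qquad \Delta U\overset{\mathrm{law}}{=}U
\end{align}
for every non-random diagonal unitary $\Delta$. Writing $T(x,e)=\langle\delta_x,T\delta_e\rangle$, we define the mean displacement as
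\begin{align*}
\mathsf D(n)=\sum_{e\in E_0}\sum_{x\in E}d(e,x)\,\EE|U^n(x,e)|^2 .
\end{align*}
Since edges have bounded length, $\mathsf D(n)\le Cn$.

\begin{defn}
A network is \emph{self-dual} if it is preserved by an orientation-reversing isometry $\tau$ which exchanges the two colours.
\end{defn}

For a tiling by regular right-angled polygons, the reflection in any side has this property.

\begin{lem}\label{lem:dual}
Such an isometry $\tau$ preserves the directions of the edges. For $\theta=\pi/4$, the operators $\tau U\tau^{-1}$ and $U$ have the same law.
\end{lem}
\begin{proof}
The map $\tau$ exchanges left with right and black with white. So it preserves directions, and $\tau(e_L)=(\tau e)_R$. Each block of $\tau S_{\pi/4}\tau^{-1}$ therefore equals
\begin{align*}
\frac1{\sqrt2}\begin{pmatrix}i&1\\1&i\end{pmatrix}
=\begin{pmatrix}i&0\\0&-i\end{pmatrix}\frac1{\sqrt2}\begin{pmatrix}1&i\\i&1\end{pmatrix}\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
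\end{align*}
The two diagonal factors are absorbed by $D$ and $D'$.
\end{proof}

Let $\mathcal A$ be the algebra of functions on $V$ which extend continuously to $V\cup\partial\HH$, with the supremum norm. A function $F\in\mathcal A$ acts on $\ell^2(E)$ by multiplication by $F(e^+)$. Its differential $dF(e)=F(e^+)-F(e^-)$ tends to zero at infinity. Since $U(x,e)=0$ unless $x^-=e^+$, we have
\begin{align}\label{eq:FU}
[F,U]=(dF)\,U .
\end{align}
We fix a point $o$ in the interior of a black face, and denote by $\vartheta$ the polar angle at $o$. An edge $e$ is seen from $o$ under an angle of at most $C\exp(-d(o,e))$.

\subsection{M\"obius transforms and divided differences}

For $0\le z<1$ let $m_z(\lambda)=(\lambda-z)/(1-z\lambda)$. The first divided difference of $m_z$ is the product $(1-z^2)(1-z\lambda)^{-1}(1-z\lambda')^{-1}$. Accordingly, for any two unitaries,
\begin{align}\label{eq:divided}
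m_z(U')-m_z(U)=(1-z^2)(1-zU')^{-1}(U'-U)(1-zU)^{-1}.
\end{align}
Put $u=m_z(U)$, $A=\sqrt{1-z^2}\,(1-zU)^{-1}$ and $B=UA$. Then $u$ is unitary, and \eqref{eq:FU} gives
\begin{align}\label{eq:Fu}
u=-z+\sqrt{1-z^2}\,B,\qquad [F,u]=A\,(dF)\,B .
\end{align}

Let $\mu_e$ be the spectral measure of $U$ at $\delta_e$. The local density of states is
\begin{align*}
\rho_z(e)=\int_\T\frac{1-|z|^2}{|1-z\lambda|^2}\,d\mu_e(\lambda),\qquad |z|<1 .
\end{align*}
For real $z$ it equals $\norm{T\delta_e}^2$ for each of $T=A,A^*,B,B^*$. We shall work with two quantities:
\begin{align*}
\kappa(\theta,z)&=\sum_{e\in E_0}\EE\sqrt{\rho_z(e)},\\
\sigma(\theta,z)&=(1-z^2)\sum_{e\in E_0}\sum_{x\in E}\bigl(1+d(e,x)\bigr)\,\EE|B(x,e)|^2 .
\end{align*}

\begin{lem}\label{lem:kappa}
We have $\EE\rho_z(e)=1$. The function $\kappa$ is continuous in $\theta$ and non-increasing in $z\in[0,1)$. Moreover,
\begin{align}\label{eq:sigma}
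\sigma(\theta,z)=(1-z^2)^2\sum_{n\ge1}z^{2n-2}\bigl(|E_0|+\mathsf D(n)\bigr)\ \ge\ 1-z^2 .
\end{align}
\end{lem}
\begin{proof}
By \eqref{eq:invariance}, $\zeta U$ has the law of $U$ for all $\zeta\in\T$. So under the expectation we may replace a function of $\rho_z(e)$ by its mean over the circle of radius $z$. Now $z\mapsto\rho_z(e)$ is positive and harmonic, with value $1$ at the origin. Its square root is superharmonic, and hence has non-increasing circular means. Continuity in $\theta$ follows by dominated convergence. The same invariance shows that $U^n(x,e)$ and $U^{n'}(x,e)$ are orthogonal in $L^2(\Omega)$ for $n\neq n'$, which gives \eqref{eq:sigma}.
\end{proof}

For a finitely supported function $h$ on $E$, the first formula in \eqref{eq:Fu} yields
\begin{align}\label{eq:finite}
\EE\norm{[h,u]}\le2\sqrt{1-z^2}\,\sum_e|h(e)|\,\EE\sqrt{\rho_z(e)}\le2\norm h_{\ell^1}\min\bigl(\kappa,\sqrt{1-z^2}\bigr).
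\end{align}

\subsection{The commutator estimate}

The geometric input is the following count.

\begin{lem}\label{lem:count}
For each $\beta>0$ there is a constant $C$ with the following property. For $x,y\in V$, let $\Gamma(x,y)$ be the set of $\gamma\in\Gamma$ such that the angle at $o$ between $\gamma x$ and $\gamma y$ is at least $\beta$. Then for all $r\ge0$,
\begin{align*}
\#\{\gamma\in\Gamma(x,y):r\le d(o,\gamma x)<r+1\}\le C,\qquad \#\Gamma(x,y)\le C\bigl(1+d(x,y)\bigr).
\end{align*}
\end{lem}
\begin{proof}
In a hyperbolic triangle, a vertex with angle at least $\beta$ lies within a distance $h=h(\beta)$ of the opposite side. So $\gamma^{-1}o$ is within $h$ of the segment $[x,y]$. The additional condition fixes $d(\gamma^{-1}o,x)$ up to $1$, and thus confines $\gamma^{-1}o$ to a set of diameter at most $4h+1$. Such a set contains a bounded number of orbit points. Only values $r\le d(x,y)+h$ occur, which gives the second bound.
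\end{proof}

\begin{prop}\label{prop:comm}
Let $\mathcal F\subset\mathcal A$ be compact and let $\varepsilon>0$. There is a constant $C$ such that, for all $\theta$ and all $z\in[0,1)$,
\begin{align}\label{eq:comm}
\EE\sup_{F\in\mathcal F}\norm{[F,u]}\le\varepsilon+C\min\bigl(\kappa(\theta,z),\sqrt{\sigma(\theta,z)}\bigr).
\end{align}
\end{prop}
\begin{rem}
The operator $dF$ in \eqref{eq:Fu} is not of trace class in general, because its decay only balances the volume growth. We gain summability by looking at matrix elements between separated sectors.
\end{rem}
\begin{proof}
We have $\norm{[F,u]}\le2\norm F$. Using a finite net in $\mathcal F$, it is therefore enough to prove \eqref{eq:comm}, for every $\varepsilon$, for a single $F$ in a dense subset of $\mathcal A$. The functions $g(\vartheta)+h$, with $g$ continuous on the circle and $h$ finitely supported, are dense. The term $h$ is covered by \eqref{eq:finite} and \eqref{eq:sigma}, so let $F=g(\vartheta)$.

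Divide the circle into $J\ge4$ equal half-open arcs $I_j$, $j\in\Z/J$. Let $g_j$ be the value of $g$ at the midpoint of $I_j$, and let $Q_j=\{e:\vartheta(e)\in I_j\}$. Given $\delta>0$, choose $J$ so large that $\widetilde F=\sum g_j\one_{Q_j}$ satisfies $\norm{F-\widetilde F}\le\delta$ and $|g_j-g_{j+1}|\le\delta$. Consider
\begin{align*}
[\widetilde F,u]=\sum_{j,l}(g_j-g_l)\,\one_{Q_j}u\one_{Q_l}.
\end{align*}
The terms with $l=j+1$ have orthogonal domains and orthogonal ranges, so their sum has norm at most $\delta$. The same holds for $l=j-1$. Hence
\begin{align}\label{eq:far}
\norm{[F,u]}\le4\delta+2\norm g\sum_{l\neq j,\,j\pm1}\norm{\one_{Q_j}u\one_{Q_l}} .
\end{align}
Fix one pair $Q=Q_j$, $Q'=Q_l$ in this sum, and put $t=\norm{\one_Qu\one_{Q'}}\le1$.

For the bound by $\sigma$, we estimate $t$ by the Hilbert--Schmidt norm. By \eqref{eq:Fu}, stationarity and Lemma \ref{lem:count},
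\begin{align}\label{eq:t1}
\EE\,t^2\le(1-z^2)\sum_{e\in E_0}\sum_{x\in E}\EE|B(x,e)|^2\;\#\{\gamma:\gamma x\in Q,\ \gamma e\in Q'\}\le C\sigma .
\end{align}

For the bound by $\kappa$, put $\beta=\pi/(3J)$. Choose a Lipschitz function $\chi$ of $\vartheta$, with values in $[0,1]$, which equals $1$ on the $2\beta$-neighbourhood of $I_j$ and $0$ on that of $I_l$. Then
\begin{align*}
\one_Qu\one_{Q'}=\one_Q[\chi,u]\one_{Q'}=\one_QA\,(d\chi)\,B\one_{Q'} .
\end{align*}
Therefore $t^2\le t\le\sqrt{XY}\le(X+Y)/2$, where
\begin{align*}
X=\sum_{e}|d\chi(e)|\sum_{x\in Q}|A(x,e)|^2,\qquad
Y=\sum_{e}|d\chi(e)|\sum_{x\in Q'}|B^*(x,e)|^2 .
\end{align*}
Each edge $e$ contributes at most $\rho_z(e)$ to $X$ and to $Y$. Let $X_r$ and $Y_r$ be the contributions of the edges with $d(o,e)\ge r$, for a large integer $r$.

We have $|d\chi(e)|\le C\exp(-d(o,e))$. If $d(o,e)\ge r$ and $d\chi(e)\ne0$, then the angle at $o$ between $e$ and any edge of $Q\cup Q'$ is at least $\beta$. So stationarity and the first bound of Lemma \ref{lem:count} give
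\begin{align*}
\EE X_r&=\sum_{e\in E_0}\sum_{x\in E}\EE|A(x,e)|^2\sum_{\gamma:\ \gamma x\in Q,\ d(o,\gamma e)\ge r}|d\chi(\gamma e)|\\
&\le C\sum_{n\ge r}\exp(-n)\sum_{e\in E_0}\EE\rho_z(e)\le C\exp(-r).
\end{align*}
The same bound holds for $Y_r$. It follows that
\begin{align}\label{eq:t2}
\EE\,t\le\sum_{d(o,e)<r}\EE\sqrt{\rho_z(e)}+\bigl(\EE X_r+\EE Y_r\bigr)^{1/2}\le C_r\,\kappa+C\exp(-r/2).
\end{align}
None of the constants depends on $\theta$ or $z$. Choosing first $\delta$ and then $r$, we obtain \eqref{eq:comm} from \eqref{eq:far}, \eqref{eq:t1} and \eqref{eq:t2}.
\end{proof}

\section{A Winding Number at Finite Resolution}\label{sec:index}

\subsection{Flux insertion}

Let $\mathcal U$ be the group of unitaries on $\ell^2(E)$ which differ from $1$ by a compact operator, with the norm topology. By a theorem of Palais \cite{Pa}, $\mathcal U$ is connected and $\pi_1(\mathcal U)\cong\Z$. The class of a loop of finite-dimensional unitaries is the winding number of its determinant. On the open set $\mathcal O=\{w\in\mathcal U:\norm{w-1}<2\}$ the principal logarithm is defined and continuous, so $\mathcal O$ is contractible.

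Let $F\in\mathcal A$ be unimodular. A \emph{potential} for $F$ is a real function $a$ on $E$ which tends to zero at infinity and satisfies $\exp(ia(e))=F(e^+)/F(e^-)$. Potentials exist, since the quotient tends to $1$. As in \eqref{eq:FU}, we have $FUF^*=\exp(ia)U$. Fix $z\in[0,1)$ and put
\begin{align*}
w_t=m_z\bigl(\exp(ita)U\bigr)\,u^*,\qquad0\le t\le1 .
\end{align*}
By \eqref{eq:divided}, $w_t-1$ is the product of the compact operator $\exp(ita)-1$ with bounded factors on both sides. These factors and their adjoints are strongly continuous in all parameters. So $w_t$ lies in $\mathcal U$ and is jointly norm continuous in $(t,a,\theta,\omega)$. Its endpoints are $w_0=1$ and $w_1=FuF^*u^*$, and $\norm{w_1-1}=\norm{[F,u]}$.

\begin{defn}
Suppose that $\norm{[F,u]}<2$. We denote by $\nu(F,a,U)\in\Z$ the class of the path $w$ followed by the path $t\mapsto\exp((1-t)\log w_1)$.
\end{defn}

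This integer is constant under continuous deformations of the data along which $\norm{[F,u]}<2$.

\subsection{The transformation rules}

\begin{lem}\label{lem:rules}
Assume that $\nu(F,a,U)$ is defined. Let $\gamma$ be an isometry which preserves the network and the directions of its edges, and let $b:E\to\Z$ be finitely supported. Then
\begin{align}
\nu(\gamma F,\gamma a,\gamma U\gamma^{-1})&=\nu(F,a,U),\label{eq:rule1}\\
\nu(F,a+2\pi b,U)&=\nu(F,a,U)+\textstyle\sum_eb(e),\label{eq:rule2}\\
\nu(\overline F,-a,\exp(ia)U)&=-\nu(F,a,U).\label{eq:rule3}
\end{align}
\end{lem}
\begin{proof}
Conjugation preserves determinants, which gives \eqref{eq:rule1}.

The segment from $0$ to $a+2\pi b$ is homotopic to the broken line through $2\pi b$. So in \eqref{eq:rule2} the new path is homotopic, with fixed endpoints, to the loop $t\mapsto m_z(\exp(2\pi itb)U)m_z(U)^*$ followed by $w$. As $z$ moves to $0$, this loop is deformed into $\exp(2\pi itb)$, whose class is $\sum b(e)$.

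The path on the left of \eqref{eq:rule3} is $w_{1-t}w_1^*$. After we close it up and multiply on the right by $w_1$, it becomes the original loop run backwards. Right translation does not change the class of a loop, since $\mathcal U$ is connected.
\end{proof}

The boundary of a face is a directed cycle. So the sum of $a$ over this boundary, which we call the \emph{flux} of $a$ through the face, lies in $2\pi\Z$. It vanishes for all but finitely many faces. Let $2\pi n(a)$ be the total flux through the black faces.

Two potentials for $F$ differ by $2\pi b$ with $b$ as above, and every edge borders exactly one black face. Thus \eqref{eq:rule2} shows that
\begin{align*}
\ind(F,U)=\nu(F,a,U)-n(a)
\end{align*}
does not depend on $a$. By \eqref{eq:rule1}, $\ind(\gamma F,\gamma U\gamma^{-1})=\ind(F,U)$ for $\gamma\in\Gamma$.

Suppose that $F$ and $F'$ are unimodular and have the same degree on $\partial\HH$. Then $F'=F\exp(i\phi)$ with a real $\phi\in\mathcal A$. Indeed, $F'/F$ has a continuous argument $\phi_0$ on $\partial\HH$, and the principal argument of $(F'/F)\exp(-i\phi_0(\vartheta))$ tends to zero at infinity. We call $\{F\exp(is\phi):0\le s\le1\}$ a \emph{segment} from $F$ to $F'$. The potentials $a+s\,d\phi$ all have the same fluxes. Consequently
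\begin{align}\label{eq:segment}
\ind(F',U)=\ind(F,U)\quad\text{if $\norm{[\,\cdot\,,u]}<2$ on a segment from $F$ to $F'$.}
\end{align}

\subsection{Concentration}

From now on we take
\begin{align*}
F=\exp(i\vartheta),\qquad a(e)=\int_ed\vartheta .
\end{align*}
The flux of $a$ is $2\pi$ through the black face containing $o$, and zero through every other face. In particular $n(a)=1$.

Let $\Sigma$ be a finite generating set of $\Gamma$. The functions $\gamma^{-1}F$, $\gamma\in\Sigma$, have degree one on $\partial\HH$. In the self-dual case, so does $G=\overline{\tau F}$. Choose a segment from $F$ to each of these functions, and let $\mathcal F$ be the union of the segments. It is a compact subset of $\mathcal A$. Put
\begin{align*}
\mathcal E=\Bigl\{\omega:\sup_{F'\in\mathcal F}\norm{[F',u]}<2\Bigr\},\qquad q(\theta,z)=1-\PP(\mathcal E).
\end{align*}
Let $I(\omega)=\ind(F,U_\omega)$ when this is defined, and $I(\omega)=*$ otherwise.

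\begin{prop}\label{prop:conc}
There are constants $q_0\in(0,1/10]$ and $c>0$, independent of $\theta$ and $z$, with the following properties.
\begin{enumerate}
\item If $q(\theta,z)<q_0$, then $\PP(I=N)\ge9/10$ for some integer $N=N(\theta,z)$.
\item If $q(\theta,z)\ge q_0$, then $\kappa(\theta,z)\ge c$ and $\sigma(\theta,z)\ge c$.
\end{enumerate}
\end{prop}
\begin{proof}
The non-trivial characters of $\Omega$ form an orthonormal basis of the functions of mean zero. They have finite supports in $E$, so the torsion-free group $\Gamma$ permutes them freely. Hence this space of functions is a multiple of the regular representation. Since $\Gamma$ is not amenable, Kesten's criterion \cite{Ke} provides a constant $K$ such that
\begin{align*}
\Var(h)\le K\sum_{\gamma\in\Sigma}\norm{h\circ\gamma-h}^2_{L^2(\Omega)},\qquad h\in L^2(\Omega).
\end{align*}
For $\omega\in\mathcal E$ and $\gamma\in\Sigma$, \eqref{eq:segment} gives $I(\gamma\omega)=\ind(\gamma^{-1}F,U_\omega)=I(\omega)$. Apply the inequality to the indicators of the events $\{I=j\}$, and sum over $j\in\Z\cup\{*\}$. With $p_j=\PP(I=j)$, we get
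\begin{align*}
1-\max_jp_j\le1-\sum_jp_j^2\le2K\sum_{\gamma\in\Sigma}\PP(I\circ\gamma\ne I)\le2K|\Sigma|\,q .
\end{align*}
Also $p_*\le q$. This proves (1), with $q_0=\min\bigl(1/10,\,1/(20K|\Sigma|)\bigr)$.

In case (2) we have $\EE\sup_{\mathcal F}\norm{[F',u]}\ge2q_0$, and we apply Proposition \ref{prop:comm} with $\varepsilon=q_0$.
\end{proof}

\subsection{Obstructions to concentration}

\begin{prop}\label{prop:selfdual}
On a self-dual network, $q(\pi/4,z)\ge q_0$ for every $z\in[0,1)$.
\end{prop}
\begin{proof}
Let $U'=\exp(i\tau a)\,\tau U\tau^{-1}$. It has the law of $U$, by Lemma \ref{lem:dual} and \eqref{eq:invariance}. The function $-\tau a$ is a potential for $G$. The fluxes of $\tau a$ through black faces are those of $a$ through white faces, so $n(-\tau a)=0$. Whenever $\ind(F,U)$ is defined, \eqref{eq:rule3} and \eqref{eq:rule1} give
\begin{align*}
\ind(G,U')=-\nu(\tau F,\tau a,\tau U\tau^{-1})=-\nu(F,a,U)=-1-\ind(F,U).
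\end{align*}
Suppose that $q<q_0$, and let $N$ be as in Proposition \ref{prop:conc}. Then $\ind(G,U)=-1-N$ with probability at least $9/10$. On the event $\mathcal E\cap\{I=N\}$, which has probability at least $8/10$, we have $\ind(G,U)=N$ by \eqref{eq:segment}. Hence $N=-1/2$, a contradiction.
\end{proof}

\begin{prop}\label{prop:general}
On any network, for every $z$ close enough to $1$ there is an angle $\theta_z$ with $q(\theta_z,z)\ge q_0$.
\end{prop}
\begin{proof}
Suppose that $q(\theta,z)<q_0$ for all $\theta$. If $I(\omega)$ is an integer at an angle $\theta$, it keeps its value at all nearby angles. By Fatou's lemma, the value $N(\theta,z)$ therefore has probability greater than $1/2$ at all angles close to $\theta$. So $N(\cdot,z)$ is locally constant, and hence constant. For $z$ near $1$ this contradicts the next lemma.
\end{proof}

\begin{lem}
As $z\to1$, we have $\PP(I=0)\to1$ for $\theta=0$, and $\PP(I=-1)\to1$ for $\theta=\pi/2$.
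\end{lem}
\begin{proof}
For $\theta=\pi/2$, $U\delta_e$ is a multiple of $\delta_{e_R}$. The potential $a$ has no flux through white faces, and faces have a bounded number of sides. So there is a real function $h$ on $E$, tending to zero at infinity, with $h(e_R)-h(e)=a(e_R)$. Then $\exp(ita)U=\exp(ith)U\exp(-ith)$, and
\begin{align*}
\norm{w_t-1}=\norm{[\exp(ith),u]}\le\norm{[h,u]} .
\end{align*}
Approximating $h$ by finitely supported functions and using \eqref{eq:finite}, we see that $\EE\norm{[h,u]}\to0$ as $z\to1$. With probability tending to one, the whole loop thus lies in $\mathcal O$. In that case $\nu(F,a,U)=0$ and $I=-n(a)=-1$.

For $\theta=0$, subtract $2\pi$ from $a$ on one edge of the face containing $o$. The new potential $a'$ has no flux through black faces. The same argument, with $e_L$ in place of $e_R$, gives $\nu(F,a',U)=0$ and $I=-n(a')=0$ with probability tending to one.
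\end{proof}

\section{Spectral Type and Transport}\label{sec:spectrum}

\subsection{First return matrices}

Let $P$ be the projection onto the span of finitely many $\delta_e$, and let $P^\perp=1-P$. For complex $|z|<1$ put
\begin{align*}
M(z)=zPU(1-zP^\perp U)^{-1}P ,
\end{align*}
regarded as a matrix on the range of $P$. It is a contraction. Indeed, let $\phi=P\phi$ and $\psi=(1-zP^\perp U)^{-1}\phi$. Then $P\psi=\phi$ and $zU\psi=M(z)\phi+P^\perp\psi$, so $\norm{M(z)\phi}\le\norm\phi$. The resolvent identity gives
\begin{align}\label{eq:renewal}
P(1-zU)^{-1}P=(1-M(z))^{-1}.
\end{align}
If a diagonal unitary $\Delta$ equals $1$ on the range of $P^\perp$, then replacing $U$ by $\Delta U$ replaces $M(z)$ by $\Delta M(z)$. For a single edge $e$ we write $f_e(z)$ for $M(z)$. In this case \eqref{eq:renewal} yields
\begin{align}\label{eq:rho-f}
\rho_z(e)=\frac{1-|f_e(z)|^2}{|1-f_e(z)|^2}.
\end{align}

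A bounded holomorphic function on the disc has radial limits almost everywhere, and these vanish only on a null set unless the function is zero. Replacing $U$ by $\zeta U$ replaces $M(z)$ by $M(\zeta z)$. By \eqref{eq:invariance} and Fubini's theorem, the limit $M(1)=\lim_{z\uparrow1}M(z)$ therefore exists almost surely. For the same reason, an entry of $M(1)$ is almost surely non-zero if the corresponding entry of $M'(0)=PUP$ is non-zero. Finally, $f_e(1)\neq1$ almost surely, because the law of $f_e(1)$ is rotation invariant.

\subsection{A zero-one law}

\begin{prop}\label{prop:01}
For $0<\theta<\pi/2$, one of the following holds.
\begin{enumerate}
\item $\kappa(\theta,z)\to0$ as $z\to1$.
\item Almost surely, every $\mu_e$ is equivalent to Lebesgue measure on $\T$.
\end{enumerate}
\end{prop}
\begin{rem}
This is a unitary counterpart of results in \cite{JL}. The last step of the proof is Aleksandrov's disintegration formula, cf.\ \cite{CMR}.
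\end{rem}
\begin{proof}
Let $\mathcal S_e$ be the event $|f_e(1)|=1$. We first show that $\mathcal S_e\subset\mathcal S_{e'}$, up to a null set, when $e'$ is a successor of $e$.

Let $M=M(1)$ be the $2\times2$ matrix attached to $(e,e')$. Since $U(e',e)\ne0$, almost surely $M_{21}\ne0$, and hence $|M_{22}|<1$. Multiply $U$ on the left by a phase $\alpha\in\T$ at the edge $e'$. By \eqref{eq:renewal} and the Schur complement formula, $f_e(1)$ becomes
\begin{align*}
f^\alpha=M_{11}+M_{12}\,y_\alpha,\qquad y_\alpha=\frac{\alpha M_{21}}{1-\alpha M_{22}} .
\end{align*}
The matrix $\diag(1,\alpha)M$ maps $(1,y_\alpha)$ to $(f^\alpha,y_\alpha)$. So $|f^\alpha|=1$ if and only if $(1,y_\alpha)$ lies in the kernel of the non-negative matrix $1-M^*M$.

The map $\alpha\mapsto y_\alpha$ is injective. If $M$ is not unitary, then $|f^\alpha|=1$ can therefore hold for at most one $\alpha$. Averaging over $\alpha$ and using \eqref{eq:invariance}, we conclude that $M$ is unitary almost surely on $\mathcal S_e$. In that case $M_{12}\ne0$ as well, and the same computation with the two edges exchanged gives $|f_{e'}(1)|=1$.

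The network is connected and every edge lies on a directed cycle, so any two edges are joined by a directed path. Thus every $\mathcal S_e$ coincides, up to a null set, with the $\Gamma$-invariant event $\mathcal S=\bigcap_e\mathcal S_e$. By ergodicity, $\PP(\mathcal S)$ is $0$ or $1$.

If $\PP(\mathcal S)=1$, then \eqref{eq:rho-f} shows that $\rho_z(e)\to0$ almost surely as $z\uparrow1$. The variables $\sqrt{\rho_z(e)}$ are bounded in $L^2(\Omega)$, and hence uniformly integrable. So (1) holds.

Suppose that $\PP(\mathcal S)=0$, and fix $e$. By Fubini's theorem, for almost every $\omega$ the function $f_e$ has a radial limit of modulus less than $1$ outside a null set $Z\subset\T$. Fix such an $\omega$. Let $\mu^\alpha$ be the spectral measure at $\delta_e$ after $U$ is multiplied on the left by a phase $\alpha$ at the edge $e$. By \eqref{eq:rho-f},
\begin{align*}
\int_\T\frac{1-|z|^2}{|1-z\lambda|^2}\,d\mu^\alpha(\lambda)=\frac{1-|f_e(z)|^2}{|1-\alpha f_e(z)|^2}.
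\end{align*}
Outside $Z$, the right side has a finite and positive radial limit. So the absolutely continuous part of $\mu^\alpha$ has positive density almost everywhere, and the singular part is carried by the null set $\{\lambda:\bar\lambda\in Z\}$. The mean of the right side over $\alpha$ is $1$, so the mean of $\mu^\alpha$ is normalized Lebesgue measure. Hence the singular part vanishes for almost every $\alpha$. In view of \eqref{eq:invariance}, this proves (2).
\end{proof}

\subsection{The main theorems}

\begin{thm}\label{thm:selfdual}
Consider the model on a self-dual network at $\theta=\pi/4$. Almost surely, every spectral measure $\mu_e$ is equivalent to Lebesgue measure. In particular, the spectrum of $U$ is the unit circle and is purely absolutely continuous. Moreover, the ballistic lower bound \eqref{eq:ballistic} holds.
\end{thm}
\begin{rem}
The order of growth in \eqref{eq:ballistic} is optimal, since $\mathsf D(n)\le Cn$.
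\end{rem}
\begin{proof}
By Propositions \ref{prop:selfdual} and \ref{prop:conc}, $\kappa(\pi/4,z)\ge c$ and $\sigma(\pi/4,z)\ge c$ for all $z$. The first bound excludes alternative (1) of Proposition \ref{prop:01}.

For the transport bound, take $z^2=1-\Lambda/N$ in \eqref{eq:sigma}, with $\Lambda>0$ fixed. Since $|E_0|+\mathsf D(n)\le Cn$, the terms with $n>N$ contribute at most $C(1+\Lambda)\exp(-\Lambda)+o(1)$ as $N\to\infty$. Therefore
\begin{align*}
c\le\frac{\Lambda^2}{N^2}\sum_{n=1}^N\mathsf D(n)+C(1+\Lambda)\exp(-\Lambda)+o(1).
\end{align*}
Choosing $\Lambda$ large gives \eqref{eq:ballistic}.
\end{proof}

\begin{thm}\label{thm:general}
For every network there is an angle $\theta_c\in(0,\pi/2)$ at which, almost surely, every $\mu_e$ is equivalent to Lebesgue measure. In particular, the spectrum of $U$ at $\theta_c$ is the unit circle and is purely absolutely continuous.
\end{thm}
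\begin{rem}
The passage to the limit below is a semicontinuity argument of the kind used for ergodic Schr\"odinger operators by Avila and Damanik \cite{AD}.
\end{rem}
\begin{proof}
Propositions \ref{prop:general} and \ref{prop:conc} provide $z_n\to1$ and angles $\theta_n$ with $\kappa(\theta_n,z_n)\ge c$. Passing to a subsequence, we may assume that $\theta_n\to\theta_c$. Fix $z<1$. By Lemma \ref{lem:kappa},
\begin{align*}
\kappa(\theta_c,z)=\lim_n\kappa(\theta_n,z)\ge\liminf_n\kappa(\theta_n,z_n)\ge c .
\end{align*}
For $\theta\in\{0,\pi/2\}$, each $\mu_e$ is finitely supported. Its law is rotation invariant, so it has almost surely no atom at $1$. Then $\rho_z(e)\to0$ almost surely, and $\kappa(\theta,z)\to0$ by uniform integrability. Hence $0<\theta_c<\pi/2$, and alternative (2) of Proposition \ref{prop:01} holds at $\theta_c$.
\end{proof}

\end{document}
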